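\documentclass{llncs}

\usepackage{times}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\eps}{\epsilon}
\newcommand{\pmax}{p_{\max}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cost}{\mathrm{cost}}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{An FPTAS for the 1-norm of Flow on a Fixed Number of Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We consider preemptively scheduling $n$ jobs that arrive over time on $m$ machines so as to minimize the total flow time, $Pm \mid r_j, pmtn \mid \sum_j (C_j-r_j)$ in the 3-field notation. The problem is NP-hard already for two machines, and no polynomial-time constant-factor approximation was known for any $m\ge 2$. We show that for every fixed $m$ an optimal schedule can be computed in pseudopolynomial time. Further, we give a fully polynomial time approximation scheme. It runs in time $(n/\eps)^{O(m)}$ and allows the machines to have different speeds.
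\end{abstract}

\section{Introduction}
\label{sec:introduction}

A server that answers requests from many clients usually has a handful of processors, and it may interrupt a job and later resume it on any one of them. A client who submits job $j$ at time $r_j$ and receives the result at time $C_j$ experiences the flow time $C_j-r_j$. A schedule is judged by a $k$-norm of these flow times, and most often by the $1$-norm, which is the total flow time.

On one machine, Shortest Remaining Processing Time (SRPT) minimizes the $1$-norm~\cite{Sch68}. Moseley, Pruhs and Stein~\cite{MPS13} proved that minimizing the $k$-norm is strongly NP-hard for every $k\in(0,1)$ and every integer $k\ge2$, and they noted that this hardness carries over to parallel processors. So these norms have no fully polynomial time approximation scheme (FPTAS) unless $P=NP$. Their argument does not apply to the $1$-norm, which is the case of most interest.

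For the $1$-norm, a second machine already defeats SRPT. Suppose that three jobs of size $2$ arrive at time $0$, and that from time $3$ on a long stream of unit jobs keeps both machines busy. SRPT finishes two jobs at time $2$, fails to finish the third by time $3$, and carries one extra job for the whole length of the stream. An optimal schedule runs the third job during $[1,2)$, while a job with less remaining work waits, and it finishes all three by time $3$.

\paragraph{Directly Related Previous Results:}
The following is known about total flow time with release dates and preemption on $m\ge2$ machines.
\begin{itemize}
\item The problem is NP-hard in the ordinary sense for every fixed $m\ge 2$~\cite{DLY90}. It is strongly NP-hard when $m$ is part of the input~\cite{BCDP15}.
\item SRPT is an $O(\log\min\{n/m,\ \pmax/p_{\min}\})$-approximation on identical machines, where $\pmax$ and $p_{\min}$ are the largest and smallest job sizes~\cite{LR07}. An $O(\log (\pmax/p_{\min}))$-approximation is known for machines of different speeds~\cite{GK06}.
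\item For fixed $m$ there are approximation schemes that run in quasi-polynomial time. Bansal~\cite{Ban05} gave one for the variant in which jobs may not migrate. Armbruster, Rohwedder and Wiese~\cite{ARW24} gave one that allows migration, for quasi-polynomially bounded input data.
\end{itemize}
Finding a polynomial-time constant-factor approximation is on the list of ten open problems of Schuurman and Woeginger~\cite{SW99}. To our knowledge this was open even for $m=2$, as was the question of whether the problem is strongly NP-hard for some fixed $m$.

\subsection{Our Results}

We settle both questions for every fixed number of machines.

\begin{theorem}
\label{thm:exact}
Given $n$ jobs with integer sizes and release dates, a preemptive schedule of minimum total flow time on $m$ identical machines can be computed in time $(n\pmax)^{O(m)}$, plus a polynomial in the input length.
\end{theorem}

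\begin{theorem}
\label{thm:fptas}
For every $\eps\in(0,1]$, a preemptive schedule on $m$ machines of arbitrary speeds whose total flow time is at most $1+\eps$ times optimal can be computed in time $(n/\eps)^{O(m)}$, times a polynomial in the input length.
\end{theorem}

Unless $P=NP$, the algorithm of Theorem~\ref{thm:exact} cannot be made polynomial even for $m=2$~\cite{DLY90}. Under the same assumption, there is neither a pseudopolynomial algorithm nor an FPTAS when $m$ is part of the input~\cite{BCDP15}, or when the $1$-norm is replaced by one of the norms treated in~\cite{MPS13}. Table~\ref{table:1} summarizes the situation.

\begin{table}
\caption{Total flow time with release dates and preemption}
\label{table:1}
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
\multicolumn{3}{|c|}{Previous Results}\\ \hline
 & Exact solution & Approximation\\ \hline
$m=1$ & SRPT & SRPT\\ \hline
fixed $m\ge2$ & NP-hard & logarithmic ratio; quasi-polynomial scheme\\ \hline\hline
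\multicolumn{3}{|c|}{Our Results}\\ \hline
 & Exact solution & Approximation\\ \hline
fixed $m\ge 2$ & pseudopolynomial & FPTAS, also with different speeds\\ \hline
\end{tabular}
\end{center}
\end{table}

Our starting point is the style of dynamic programming used by Baptiste~\cite{Bap99}, in which a subproblem consists of a time interval and the jobs released in it that lie below some threshold. Call a job small if its remaining size is at most the threshold, and large otherwise. Under SRPT on one machine, a large job runs only when no small job is present. The moments at which large jobs run therefore cut time into independent subproblems. On several machines this fails, since an optimal schedule may have to run a large job while arbitrarily many small jobs wait.

Two ideas overcome this. The first is that a job that overtakes a waiting job can be assumed to run alongside it from then on. A similar normal form was used for equal-length jobs in~\cite{BBC07}. It implies that fewer than $m$ jobs overtake during any one stretch of congestion. The second idea is the main one. Before such a stretch ends, there is a moment at which the small jobs that are present, however numerous, can be read off the input with the help of $O(m)$ numbers. We find this moment by following a chain of overtaking jobs, and the chain is short because all of its members must eventually run simultaneously. Cutting time at these moments leaves only $O(m)$ large jobs to be remembered in each subproblem.

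The next subsection mentions some further related work. Section~\ref{sec:prelim} introduces a slotted version of the problem, and Section~\ref{sec:slotted} solves this version exactly. Section~\ref{sec:exact} derives Theorem~\ref{thm:exact}, and Section~\ref{sec:fptas} derives Theorem~\ref{thm:fptas}.

\subsection{Other Related Results}

When all jobs have the same size, total flow time can be minimized in polynomial time on any number of identical machines~\cite{BBC07}. The total completion time has the same optimal schedules as the total flow time, but it is easier to approximate, and it has a polynomial time approximation scheme~\cite{Afr99}. On one machine, weighted flow time also has such a scheme~\cite{ARW23}. Online, the logarithmic ratio of SRPT is the best possible for $m\ge2$~\cite{LR07}.

\section{Preliminaries}
\label{sec:prelim}

There are $n\ge2$ jobs. Job $j$ has a rational size $p_j>0$ and a rational release date $r_j$. The machines have rational speeds $1=v_1\ge\dots\ge v_m>0$, and they are \emph{identical} if all speeds are $1$. At any time a machine processes at most one job, and a job is processed by at most one machine. Jobs may be preempted and may migrate. Every schedule has total flow time at least $\pmax$. Running the jobs in order of release on machine $1$ gives total flow time at most $\Delta=n^2\pmax$.

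If two consecutive release dates differ by more than $2\Delta$, we split the instance there and solve the parts separately. In a $2$-approximate schedule of a part, every flow time is at most $2\Delta$, so the resulting schedules do not overlap. Also, the optimum of the whole instance is at least the sum of the optima of the parts. After shifting time we may thus assume that all release dates lie in $[\Delta,2n\Delta]$. Every schedule of total flow time at most $\Delta$ then ends by time $T=3n\Delta$.

In the \emph{slotted problem} there are slots $0,1,\dots,H-1$, where slot $t$ starts at time $t$. Slot $t$ has a capacity $\mu_t\in\{0,\dots,m\}$ and a price $\gamma_t\ge0$. Sizes and release dates are integers, with $p_j\ge1$ and $1\le r_j<H$. A schedule runs at most $\mu_t$ distinct jobs in slot $t$, and it runs job $j$ in exactly $p_j$ slots, none of them before $r_j$. We only consider instances that have a schedule, so $\pmax\le H$.

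The \emph{remaining size} $q_j(t)$ is $p_j$ minus the number of slots before $t$ in which $j$ runs. Job $j$ is \emph{alive} at time $t$ if $r_j\le t$ and $q_j(t)>0$. It \emph{waits} in slot $t$ if it is alive at time $t$ and does not run in slot $t$. The \emph{cost} of a schedule is the sum over all slots $t$ of $\gamma_t$ times the number of jobs alive at time $t$. With unit prices, this is the total flow time.

The \emph{profile} of a set of jobs at time $t$ is the vector $z=(z_1,\dots,z_{\pmax})$ in which $z_x$ counts the jobs of the set that are alive at time $t$ with remaining size $x$. We write $|z|=\sum_x z_x$, and we write $c(t)$ for the profile of the set of all jobs. For $s\le t$, let $a_x(s,t)$ be the number of jobs of size $x$ that are released in $(s,t]$. The numbers $a_x(s,t)$ depend only on the input.

We use two classical facts. The first is the integrality of the transportation polytope.

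\begin{fact}
\label{fact:integral}
Give each job a set of allowed slots. Consider the vectors $(y_{jt})$ with entries in $[0,1]$ that vanish outside the allowed slots and satisfy $\sum_t y_{jt}=p_j$ for all $j$ and $\sum_j y_{jt}\le\mu_t$ for all $t$. If there is such a vector, then every linear function is minimized over these vectors by an integral one.
\end{fact}

\begin{fact}[Gonzalez and Sahni~\cite{GS78}]
\label{fact:gs}
Given amounts of work on distinct jobs can be processed preemptively in an interval of length $\delta$ if and only if, for every $u$, any $u$ of the amounts sum to at most $\delta(v_1+\dots+v_{\min\{u,m\}})$. If so, a schedule can be found in polynomial time.
\end{fact}

\section{Exact Algorithm for the Slotted Problem}
\label{sec:slotted}

In this section we prove the following theorem.

\begin{theorem}
\label{thm:slotted}
A minimum-cost schedule for the slotted problem can be computed with $(nH)^{O(m)}$ arithmetic operations.
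\end{theorem}

The algorithm only stores profiles that have a short description. A vector $(z_1,\dots,z_\theta)$ has a \emph{$K$-piece description at time $t$} if $\{1,\dots,\theta\}$ can be partitioned into at most $K$ intervals $I$, each of one of two types:
\begin{itemize}
\item $I$ is a single size $x$, in which case $z_x$ is arbitrary, or
\item there is a time $s\in\{0,\dots,t\}$ such that $z_x=a_x(s,t)$ for all $x\in I$.
\end{itemize}
Taking $s=t$ shows that an interval of zeros is of the second type. Hence a vector with at most $u$ nonzero entries has a $(2u+1)$-piece description.

\paragraph{The Dynamic Program:}
A \emph{subproblem} is a tuple $\pi=(s,e,X,A,Y)$, where $0\le s<e\le H$ are times, $X$ and $Y$ are profiles, and $A$ is a set of input jobs released in $(s,e]$. A schedule for $\pi$ starts at time $s$ with jobs whose profile is $X$, and it receives the jobs of $A$ at their release dates. It uses slots $s,\dots,e-1$ within their capacities, and it must reach profile $Y$ at time $e$. Its cost is summed over these slots.

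The subproblem is \emph{admissible} if both of the following hold.
\begin{itemize}
\item $|X|,|Y|\le n$, and $X$ and $Y$ have $12m$-piece descriptions at times $s$ and $e$, respectively.
\item For some $\theta\in\{0,\dots,\pmax\}$, the set $A$ consists of all jobs of size at most $\theta$ released in $(s,e]$, and at most $2m$ other jobs.
\end{itemize}
For an admissible $\pi$, let $\val(\pi)$ be the smallest of the following candidates, or $\infty$ if there is none.
\begin{itemize}
\item \textbf{Slot:} If $e=s+1$ and $\pi$ has a schedule, then $\gamma_s|X|$ is a candidate.
\item \textbf{Split:} Let $s<t<e$, and let $A_1$ and $A_2$ be the jobs of $A$ released in $(s,t]$ and in $(t,e]$. If $\pi_1=(s,t,X,A_1,Z)$ and $\pi_2=(t,e,Z,A_2,Y)$ are admissible, then $\val(\pi_1)+\val(\pi_2)$ is a candidate.
\item \textbf{Freeze:} Let $\pi'=(s,e,X',A',Y')\neq\pi$ be admissible, with $X'\le X$ and $A'\subseteq A$. Suppose that for every $x$, $Y_x-Y'_x$ equals $X_x-X'_x$ plus the number of jobs of size $x$ in $A\setminus A'$. Then a candidate is
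\[
\val(\pi')+|X-X'|\sum_{t=s}^{e-1}\gamma_t+\sum_{j\in A\setminus A'}\ \sum_{t=r_j}^{e-1}\gamma_t .
\]
\end{itemize}
Intuitively, Freeze sets aside jobs that do not run between $s$ and $e$. The whole instance is the admissible subproblem $\pi^*$ with $s=0$, $e=H$, $X=Y=0$ and $A$ equal to the set of all jobs. The algorithm returns the schedule behind $\val(\pi^*)$.

\begin{lemma}
\label{lem:sound}
All values $\val(\pi)$ can be computed with $(nH)^{O(m)}$ operations. Whenever $\val(\pi)$ is finite, the computation yields a schedule for $\pi$ of that cost.
\end{lemma}
\begin{proof}
A $12m$-piece description is given by at most $12m$ breakpoints, and one count or one time for each piece. The set $A$ is given by $s$, $e$, $\theta$ and at most $2m$ jobs. So there are $(nH)^{O(m)}$ admissible subproblems. Each rule refers only to subproblems for which the pair $(e-s,\ |X|+|A|)$ is lexicographically smaller, so we can treat the subproblems in this order. The condition in Slot is tested by trying all sets of at most $\mu_s$ jobs.

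The second claim follows by induction. For Split we concatenate the two schedules, which is possible because jobs with equal remaining sizes are interchangeable. For Freeze we use the schedule for $\pi'$ and never run the additional jobs.
\qed
\end{proof}

It remains to show that $\val(\pi^*)$ is at most the optimal cost. The argument has five steps.
\begin{itemize}
\item Lemma~\ref{lem:normal} provides an optimal schedule in a normal form.
\item Lemma~\ref{lem:tied} shows that few jobs overtake during a stretch of congestion.
\item Lemma~\ref{lem:simple} shows that after a large job runs, and before the congestion ends, the small jobs have a short description at some time.
\item Lemma~\ref{lem:few} shows that few large jobs run between two such times.
\item Lemma~\ref{lem:complete} concludes that the dynamic program can assemble the optimal schedule.
\end{itemize}

\begin{lemma}
\label{lem:normal}
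There are an optimal schedule and a total order $\prec$ on the jobs such that the following hold whenever $w\prec j$.
\begin{itemize}
\item[(N1)] $q_w(t)\le q_j(t)$ at all times $t\ge\max\{r_w,r_j\}$.
\item[(N2)] If $j$ runs in a slot in which $w$ waits, then $j$ runs in every later slot in which $w$ runs.
\end{itemize}
\end{lemma}
\begin{proof}
Among the optimal schedules, take one that maximizes $\Phi=\sum_t\sum_x x^2c_x(t)$. Let $u_x(t)$ be the number of jobs with remaining size $x$ that it runs in slot $t$.

We first relabel the jobs. Maintain a list of all released jobs, including completed ones, sorted by nondecreasing remaining size. Insert each job at its release date so that the list stays sorted. In slot $t$, for every $x\ge1$, run the first $u_x(t)$ jobs of the list that have remaining size $x$. This keeps the list sorted without any reordering. By induction on $t$, the new schedule has the same profiles $c(t)$ as the old one, so it has the same cost and the same $\Phi$. Let $\prec$ be the order of the final list. Then (N1) holds.

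Suppose that (N2) fails. Then there are $w\prec j$ and slots $t<t'$ such that $j$ runs in $t$ while $w$ waits, and $w$ runs in $t'$ while $j$ does not. By (N1), $j$ is alive at time $t'$. Run $w$ instead of $j$ in slot $t$, and run $j$ instead of $w$ in slot $t'$. The result is a feasible schedule in which no job completes later, so it is optimal. At each time in $(t,t']$ the pair $(q_w,q_j)$ has become $(q_w-1,q_j+1)$, and all other remaining sizes are unchanged. Since $q_w\le q_j$, this strictly increases $\Phi$, a contradiction.
\qed
\end{proof}

Fix this schedule and this order for the rest of the section. For a job $b$, call a slot \emph{$b$-congested} if some job $w\prec b$ waits in it. By (N1), the last slot in which $b$ runs is not $b$-congested.

Say that a set $B$ of jobs is \emph{tied} to a job $w\notin B$ at time $t$ if $w$ is alive at time $t$, and all jobs of $B$ run in every slot $t'\ge t$ in which $w$ runs. There is at least one such slot, so a tied set has at most $m-1$ jobs.

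\begin{lemma}
\label{lem:tied}
Let slot $t$ be $b$-congested, and let $B$ be a set of jobs $j\succeq b$ that is tied to $w$ at time $t$. Assume that $w\prec b$ or that $w$ runs in slot $t$. Let $B'$ consist of $B$ and all jobs $j\succeq b$ that run in slot $t$. Then $B'$ is tied at time $t+1$ to some job $w'\prec b$.

In particular, at most $m-1$ jobs $j\succeq b$ run during any interval of $b$-congested slots.
\end{lemma}
\begin{proof}
If $w$ waits in slot $t$, then $w\prec b$, and we take $w'=w$. The jobs of $B$ remain tied to $w$, and (N2) applies to the jobs that were added. If $w$ runs in slot $t$, then all of $B$ runs in slot $t$, and hence so does all of $B'$. Let $w'\prec b$ be a job that waits in slot $t$. Then (N2) applies to every job of $B'$.

For the last statement, start with the empty set, tied to a job $w\prec b$ that waits in the first slot of the interval. Then apply the first statement to each slot in turn.
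\qed
\end{proof}

For $\theta\in\{0,\dots,\pmax\}$, call a time $t$ \emph{$\theta$-simple} if $(c_1(t),\dots,c_\theta(t))$ has an $8m$-piece description at time $t$. Every time is $0$-simple, and for $\theta\ge1$ every $\theta$-simple time is $(\theta-1)$-simple. The next lemma is the core of the proof.

\begin{lemma}
\label{lem:simple}
Suppose that job $b$ runs in slot $s$ and that $q_b(s)>\theta$. Let $y\ge s$ be the first slot from $s$ on that is not $b$-congested. Then some time in $[s,y]$ is $\theta$-simple.
\end{lemma}
\begin{proof}
We construct jobs $b_0\succ b_1\succ\dots\succ b_L$ and slots $t_0<t_1<\dots<t_L$ such that $b_i$ runs in slot $t_i$. We write $h_i=q_{b_i}(t_i)$. Start with $b_0=b$ and $t_0=s$.

Given $b_i$ and $t_i$, let $y_i\ge t_i$ be the first slot from $t_i$ on that is not $b_i$-congested. If $y_i=t_i$, stop and set $L=i$. Otherwise consider all pairs $(j,t)$ such that $j\prec b_i$ and $j$ runs in slot $t\in(t_i,y_i]$. Let $(b_{i+1},t_{i+1})$ be such a pair that maximizes $q_j(t)$. Break ties in favor of the job that is last in the order $\prec$.

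A job $j\prec b_i$ cannot wait in slot $y_i$. So if it is alive at a time $t\in(t_i,y_i]$, then it runs in some slot of $[t,y_i]$, and in the first such slot its remaining size is still $q_j(t)$. Some job $j\prec b_i$ waits in slot $t_i$ and is therefore alive at time $t_i+1$, so a pair exists. The same observation gives the following property.
\begin{itemize}
\item[$(*)$] If $j\prec b_i$ is alive at a time $t\in(t_i,y_i]$, then $q_j(t)\le h_{i+1}$, and equality implies $j\preceq b_{i+1}$.
\end{itemize}
The construction stops, because the jobs $b_i$ decrease in the order $\prec$. A slot that is not $b_i$-congested is not $b_{i+1}$-congested either, so $y_{i+1}\le y_i$. Hence the time $\tau=t_L=y_L$ lies in $[s,y]$, and it lies in $(t_i,y_i]$ for every $i<L$. We will show that $\tau$ is $\theta$-simple.

Let $B$ be the set of jobs $j$ for which there is an $i<L$ such that $j\succeq b_i$ and $j$ runs in a slot of $[t_i,t_{i+1})$. We claim that $|B|\le m-1$. This is clear if $L=0$. Otherwise, start with the empty set, tied to a job $w\prec b_0$ that waits in slot $t_0$. Apply Lemma~\ref{lem:tied} to the slots $t_0,\dots,\tau-1$ in turn, using $b_i$ in the role of $b$ for the slots in $[t_i,t_{i+1})$. These slots are $b_i$-congested, as $t_{i+1}\le y_i$.

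The other hypotheses of Lemma~\ref{lem:tied} need to be checked only at a slot $t_{i+1}<\tau$, where $b_{i+1}$ takes over from $b_i$. At that point the current set consists of jobs $j\succeq b_i\succ b_{i+1}$, and it is tied to a job $w\prec b_i$ that is alive at time $t_{i+1}$. If $w\succ b_{i+1}$, then (N1) gives $q_w(t_{i+1})\ge h_{i+1}$, contradicting $(*)$. So either $w\prec b_{i+1}$, or $w$ is the job $b_{i+1}$, which runs in slot $t_{i+1}$. The hypotheses therefore hold. The final tied set is $B$, which proves the claim.

Since $b_0,\dots,b_{L-1}\in B$, we also get $L\le m-1$. Furthermore, for every $i<L$,
\begin{equation}
\label{eq:frozen}
\mbox{a job $j\succeq b_i$ with $j\notin B$ does not run in any slot of $[t_i,\tau)$.}
\end{equation}
Indeed, such a slot lies in $[t_{i'},t_{i'+1})$ for some $i'\ge i$, and $j\succeq b_i\succeq b_{i'}$.

Now \emph{mark} the following sizes:
\begin{itemize}
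\item $h_1,\dots,h_L$;
\item $p_j$ and $q_j(\tau)$, for each $j\in B$;
\item $q_j(\tau)$, for each job $j\prec b_L$ that is alive at time $\tau$.
\end{itemize}
Slot $\tau$ is not $b_L$-congested, so the jobs in the last item all run in it together with $b_L$. Thus at most $4(m-1)$ sizes are marked. Partition $\{1,\dots,\theta\}$ into the single marked sizes and the maximal intervals of unmarked sizes. This gives at most $8m$ pieces. Let $I$ be an unmarked piece. It lies below $h_0$ and contains none of $h_1,\dots,h_L$. So it either lies below $h_L$, or strictly between $h_{i+1}$ and $h_i$ for some $i<L$ with $h_{i+1}<h_i$.

Suppose first that $I$ lies below $h_L$. By (N1), a job that is alive at time $\tau$ with remaining size less than $h_L$ precedes $b_L$, and so its remaining size is marked. Hence $c_x(\tau)=0$ for all $x\in I$.

Suppose next that $h_{i+1}<x<h_i$ for all $x\in I$. We show that $c_x(\tau)=a_x(t_i,\tau)$ for all $x\in I$, by showing that both sides count the same jobs.

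Let $j$ be alive at time $\tau$ with $q_j(\tau)=x$. Then $j\notin B$ because $x$ is unmarked, and $j\succeq b_i$ by $(*)$. By (\ref{eq:frozen}), $j$ does not run in $[t_i,\tau)$. If $r_j\le t_i$, then (N1) would give $x=q_j(t_i)\ge h_i$, which is false. So $j$ is released in $(t_i,\tau]$, and $p_j=x$.

Conversely, let $j$ be released in $(t_i,\tau]$ with $p_j=x$. Again $j\notin B$ because $x$ is unmarked, and $j\succeq b_i$ by $(*)$ applied at time $r_j$. By (\ref{eq:frozen}), $j$ is alive at time $\tau$ with $q_j(\tau)=x$.

Thus our partition is an $8m$-piece description at time $\tau$.
\qed
\end{proof}

Let $\Lambda(\theta,s,e)$ be the set of jobs $j$ that run in some slot $t\in[s,e)$ with $q_j(t)>\theta$.

\begin{lemma}
\label{lem:few}
If no time in $[s,e)$ is $\theta$-simple, then $|\Lambda(\theta,s,e)|\le m-1$.
\end{lemma}
\begin{proof}
Assume that $\Lambda(\theta,s,e)$ is not empty, and let $b$ be its first job in the order $\prec$. Let $b$ run in slot $t_0\in[s,e)$ with $q_b(t_0)>\theta$. By Lemma~\ref{lem:tied}, it suffices to show that all slots in $[s,e)$ are $b$-congested.

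If some slot in $[t_0,e)$ were not $b$-congested, then Lemma~\ref{lem:simple} would give a $\theta$-simple time in $[t_0,e)$. So consider a slot $t\in[s,t_0)$. Time $t$ is not $\theta$-simple and $2m+1\le 8m$, so more than $m$ jobs are alive at time $t$ with remaining size at most $\theta$. One of them, say $w$, waits in slot $t$. We have $q_w(t_0)\le\theta<q_b(t_0)$, and so $w\prec b$ by (N1). Hence slot $t$ is $b$-congested.
\qed
\end{proof}

For a set $S$ of jobs and times $s<e$, let $\pi(S,s,e)$ be the subproblem $(s,e,X,A,Y)$ in which $X$ and $Y$ are the profiles of $S$ at times $s$ and $e$, and $A$ is the set of jobs of $S$ released in $(s,e]$. Let $\cost(S,s,e)$ be the cost that the jobs of $S$ incur in slots $s,\dots,e-1$ of our fixed schedule. Call a triple $(\theta,s,e)$ \emph{good} if $s$ and $e$ are $\theta$-simple and $|\Lambda(\theta,s,e)|\le 2m-1$. Define
\[
S(\theta,s,e)=\{j : q_j(s)\le\theta\}\ \cup\ \Lambda(\theta,s,e).
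\]
Note that $q_j(s)=p_j$ for a job that is released after time $s$.

\begin{lemma}
\label{lem:complete}
Let $(\theta,s,e)$ be good, and let $S=S(\theta,s,e)$. Then $\pi(S,s,e)$ is admissible and $\val(\pi(S,s,e))\le\cost(S,s,e)$.
\end{lemma}
\begin{proof}
We use induction on $\theta$. A job outside $S$ has remaining size greater than $\theta$ at time $s$, and it is not in $\Lambda(\theta,s,e)$. So it does not run in $[s,e)$, and its remaining size stays above $\theta$ through time $e$. Consequently, at every time $t\in[s,e]$, the set $S$ consists of all jobs with $q_j(t)\le\theta$ and at most $2m-1$ other jobs.

Let $s=t_0<t_1<\dots<t_L=e$ be all the integer times in $[s,e]$ if $\theta=0$, and all the $(\theta-1)$-simple times in $[s,e]$ otherwise. Consider the profile of $S$ at a time $t_i$. On the sizes up to $\theta$ it agrees with $c(t_i)$. So the sizes below $\theta$ need at most $8m$ pieces, and the size $\theta$ needs one piece. At most $2m-1$ entries above $\theta$ are nonzero, so these sizes need at most $4m-1$ pieces. The profile therefore has a $12m$-piece description at time $t_i$. Moreover, the jobs of $S$ released in $(t_i,t_{i'}]$ are all those of size at most $\theta$ and at most $2m-1$ others. Hence $\pi(S,t_i,t_{i'})$ is admissible for all $i<i'$. By repeated use of Split, it now suffices to show that for each $i<L$,
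\begin{equation}
\label{eq:piece}
\val(\pi(S,t_i,t_{i+1}))\le\cost(S,t_i,t_{i+1}).
\end{equation}

If $\theta=0$, then $t_{i+1}=t_i+1$, and (\ref{eq:piece}) follows from Slot. So let $\theta\ge1$. No time strictly between $t_i$ and $t_{i+1}$ is $(\theta-1)$-simple, and at most $m$ jobs run in slot $t_i$. Lemma~\ref{lem:few} thus gives $|\Lambda(\theta-1,t_i,t_{i+1})|\le m+(m-1)$, so $(\theta-1,t_i,t_{i+1})$ is good.

Let $S'=S(\theta-1,t_i,t_{i+1})$. Every job of $S'$ either runs in $[s,e)$ or has remaining size at most $\theta$ at time $t_i$. Hence $S'\subseteq S$. The jobs outside $S'$ do not run in $[t_i,t_{i+1})$. So either $\pi(S',t_i,t_{i+1})=\pi(S,t_i,t_{i+1})$, or Freeze applies to these two subproblems. In both cases,
\[
\val(\pi(S,t_i,t_{i+1}))\le\val(\pi(S',t_i,t_{i+1}))+\cost(S\setminus S',t_i,t_{i+1}).
\]
The induction hypothesis bounds the first term on the right by $\cost(S',t_i,t_{i+1})$. This proves (\ref{eq:piece}).
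\qed
\end{proof}

No job is alive at time $0$ or at time $H$, and $\Lambda(\pmax,0,H)$ is empty. So $(\pmax,0,H)$ is good, and $S(\pmax,0,H)$ is the set of all jobs. By Lemma~\ref{lem:complete}, $\val(\pi^*)$ is at most the optimal cost. Together with Lemma~\ref{lem:sound}, this proves Theorem~\ref{thm:slotted}.

\section{Pseudopolynomial Algorithm for Identical Machines}
\label{sec:exact}

In this section the machines are identical and the input is integral. We use the slotted instance with the same jobs, with $H=T+1$, and with $\mu_t=m$ and $\gamma_t=1$ for all $t$. Every slotted schedule is a preemptive schedule whose total flow time equals its cost. The converse direction is a special case of an integrality theorem in~\cite{BCK12}. We include the short proof.

\begin{lemma}
\label{lem:integral}
For every preemptive schedule that ends by time $T$, there is a slotted schedule whose total flow time is no larger.
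\end{lemma}
\begin{proof}
Let $C_j$ be the completion times, and let $d_j=\lfloor C_j\rfloor$. Let $y_{jt}$ be the amount of job $j$ that is processed during $[t,t+1)$. Then $y$ satisfies the constraints of Fact~\ref{fact:integral}, with allowed slots $r_j,\dots,d_j$ for job $j$. Also $y_{j,d_j}\le C_j-d_j$. So there is an integral solution $y'$ with $\sum_j y'_{j,d_j}\le\sum_j(C_j-d_j)$. It is a slotted schedule in which job $j$ completes by time $d_j+y'_{j,d_j}$. These times sum to at most $\sum_jC_j$.
\qed
\end{proof}

An optimal slotted schedule is therefore an optimal preemptive schedule. Since $H=O(n^3\pmax)$, Theorem~\ref{thm:exact} follows from Theorem~\ref{thm:slotted}.

\section{FPTAS for Machines with Different Speeds}
\label{sec:fptas}

We now allow arbitrary rational sizes, release dates and speeds. We may assume that $1/\eps$ is an integer. As in the network flow formulation of Federgruen and Groenevelt~\cite{FG86}, we view machines of different speeds as layers of identical machines. Each layer will become one slot. Set
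\[
\delta=\frac{\eps\,\pmax}{4n^2},\qquad G=\frac{T}{\delta}=\frac{12n^5}{\eps},\qquad g_i=\lfloor Gv_i\rfloor\quad(1\le i\le m).
\]

\paragraph{The Reduction:}
\begin{itemize}
\item \textbf{Frames:} Starting at time $0$, cut time into $G+4n$ frames of length $\delta$. Each frame is represented by $G$ consecutive slots, so $H=G(G+4n)$.
\item \textbf{Jobs:} One unit of work in the slotted instance stands for $\delta/G$ work. Round each size up to a whole number of units. Round each release date $r_j$ up to the start $r'_j$ of a frame, and release the job at the first slot of this frame.
\item \textbf{Capacities:} The $\ell$th slot of each frame has capacity $m_\ell=|\{i: g_i\ge\ell\}|$.
\item \textbf{Prices:} The first slot of each frame has price $1$. All other slots have price $0$.
\end{itemize}
For a slotted schedule, let $E_j$ be the time at which the frame containing the last slot of job $j$ ends. The cost of the schedule is $\sum_j(E_j-r'_j)/\delta$, so an optimal slotted schedule minimizes $\sum_jE_j$. Since $g_1\ge\dots\ge g_m$, the number $\min\{u,m_\ell\}$ counts the machines $i\le u$ with $g_i\ge\ell$. Summing over $\ell$ gives, for every $u\ge0$,
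\begin{equation}
\label{eq:layers}
\sum_{\ell=1}^{G}\min\{u,m_\ell\}=\sum_{i=1}^{\min\{u,m\}}g_i .
\end{equation}

\begin{lemma}
\label{lem:back}
Any slotted schedule can be converted in polynomial time into a preemptive schedule of the original instance in which each job $j$ completes by time $E_j$.
\end{lemma}
\begin{proof}
In the slots of one frame, any $u$ jobs together receive at most $\sum_\ell\min\{u,m_\ell\}$ units. By (\ref{eq:layers}) and $g_i\le Gv_i$, this is at most $\delta(v_1+\dots+v_{\min\{u,m\}})$ work. By Fact~\ref{fact:gs}, the machines can process these amounts during the frame. This completes every job, and it respects the release dates, because sizes and release dates were rounded up.
\qed
\end{proof}

\begin{lemma}
\label{lem:forth}
For every preemptive schedule of the original instance with completion times $C_j\le T$, there is a slotted schedule with $E_j\le C_j+4n\delta$ for all $j$.
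\end{lemma}
\begin{proof}
Delay the given schedule by $\delta$, so that it respects the rounded release dates. Then slow each machine $i$ down to speed $g_i/G$. Machine $1$ keeps speed $1$, and no speed drops by more than $1/G$. A job is processed for at most $T$ time in total, so it loses at most $T/G=\delta$ work. Rounding its size adds at most $\delta$ work.

For each job, at the moment at which it used to complete, insert a period of length $2\delta$ in which machine $1$ finishes this job, and postpone the rest of the schedule. We obtain a schedule for the rounded jobs on the slowed machines. In it, job $j$ completes by time $C_j+(2n+1)\delta$. So it completes within a frame that ends by time $C_j+(2n+2)\delta\le C_j+4n\delta$.

Fix a frame, and let $x_j$ be the number of units of job $j$, possibly fractional, that are processed during it. Machine $i$ processes at most $g_i$ units per frame. So by (\ref{eq:layers}), every set $U$ of jobs satisfies
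\[
\sum_{j\in U}x_j\le\sum_{\ell=1}^{G}\min\{|U|,m_\ell\}.
\]
Consider the network in which job $j$ supplies $x_j$ units, each job has an arc of capacity $1$ to each slot of the frame, and the $\ell$th slot absorbs at most $m_\ell$ units. The inequalities above are the cut conditions of this network. By the max-flow min-cut theorem, the amounts $x_j$ can be distributed fractionally over the slots of the frame.

Doing this for every frame gives a vector as in Fact~\ref{fact:integral}, where the allowed slots of job $j$ are those of the frames from $r'_j$ up to and including the frame in which $j$ completes. An integral vector with the same allowed slots is the required slotted schedule.
\qed
\end{proof}

The algorithm solves the slotted instance by Theorem~\ref{thm:slotted} and converts the result by Lemma~\ref{lem:back}. Let $\mathrm{OPT}$ be the optimal total flow time, and recall that $\pmax\le\mathrm{OPT}\le\Delta$. By Lemma~\ref{lem:forth}, the total flow time of the output is at most
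\[
\sum_j(E_j-r_j)\le\mathrm{OPT}+4n^2\delta=\mathrm{OPT}+\eps\,\pmax\le(1+\eps)\,\mathrm{OPT}.
\]
Since $H=O(n^{10}/\eps^2)$, the dynamic program takes $(n/\eps)^{O(m)}$ operations. This proves Theorem~\ref{thm:fptas}.

\section{Conclusion}

On any fixed number of machines, total flow time can be minimized in pseudopolynomial time if the machines are identical, and it has an FPTAS even if their speeds differ. The $1$-norm thus remains easier than the norms of~\cite{MPS13} when processors are added. Capacities and prices in Theorem~\ref{thm:slotted} are arbitrary. So in slotted time the same algorithm handles machines that are unavailable in given slots, and any objective $\sum_j f(C_j)$ with a common nondecreasing function $f$.

The most natural remaining question is whether a constant-factor approximation, or even a polynomial time approximation scheme, exists when $m$ is part of the input. Our results do not give one. A second question is whether weighted flow time, and the other $k$-norms of flow, can be approximated within a constant factor in polynomial time on two machines. Property (N1) fails for these objectives, because jobs with equal remaining sizes are no longer interchangeable.

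\end{document}
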